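\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\OPT}{\mbox{\sc Opt}}
\newcommand{\PC}{\mbox{\sc Proportional}}
\newcommand{\GD}{\mbox{\sc GreedyDual}}
\newcommand{\cost}[2]{{\cal C}_r({#1},{#2})}
\newcommand{\E}{\mathbb{E}}

\title{Resource Augmentation and Loose Competitiveness:\\
A Dichotomy for the $k$-Server Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In weighted caching, a deterministic on-line strategy with $k$ servers can
stay within a factor $\frac{k}{k-h+1}$ of the optimum with $h$ servers, and is
therefore loosely $O(1)$-competitive. We determine exactly which metric spaces
have these two properties, up to constant factors. The answer depends only on
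the {\em rank} of the space, the depth of its deepest binary hierarchy of
well-separated clusters.

If the rank is finite, one deterministic strategy is
$O(\frac{k}{k-h+1})$-competitive for all $h\le k$, and is loosely
$O(1)$-competitive. The main step is a ratio of
$O(D\log D\cdot\frac{k}{k-h+1})$ on trees of depth $D$, where the previous
deterministic bound was exponential in $D$.

If the rank is infinite, as on the line, additional servers can be useless
on-line. For each $\epsilon>0$ there is an $h$ such that every randomized
strategy, with any number of servers, can be made to pay a $1-\epsilon$
fraction of the {\em one-server} cost, while the optimum with $h$ servers pays
an $\epsilon$ fraction. So on every such space the ratio is at least
$(\log h)^{1/2-o(1)}$ for all $k$, and no strategy is loosely
$O(1)$-competitive. The previous lower bound was $\Omega(\log\log h)$, on one
specially built tree.
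\end{abstract}

Background, results and earlier work are in \S1. We treat spaces of finite rank
in \S2 and spaces of large or infinite rank in \S3. In \S4 we turn to loose
competitiveness and assemble the dichotomy. Open questions are in \S5.

\section{Introduction}

In the {\em $k$-server problem} \cite{MMS}, requests arrive one at a time at
points of a metric space $(M,d)$. Each must be served, before the next is seen,
by moving one of $k$ servers to it. The cost is the total distance traveled.
Paging is the case of a uniform metric, and weighted caching is essentially the
case of a weighted star.

Against an optimum with equally many servers, the geometry of $M$ makes no
difference to a deterministic strategy. The best ratio is $k$ on every space
with more than $k$ points, by the lower bound of \cite{MMS} and the recent
proof of the $k$-server conjecture \cite{CKZ}.

For caching there are two much more encouraging guarantees. The first is that
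the ratio falls to $\frac{k}{k-h+1}$ when the optimum has only $h\le k$
servers. Sleator and Tarjan \cite{ST} proved this for paging, and Young
\cite{Y94} proved it for weighted caching with his strategy \GD. The second is
{\em loose competitiveness} \cite{Y94,Y02}: on any sequence, for most $k$, the
cost is either negligible or within a constant factor of optimal. Manasse,
McGeoch and Sleator \cite{MMS} asked whether the first guarantee extends to
other metric spaces. Some positive and some negative examples are known. We
classify all metric spaces with respect to both guarantees.

We use the following conventions.
\begin{itemize}
\item A request sequence is written $r=r_0,r_1,\ldots,r_T$. As in \cite{Y94},
all servers start on $r_0$.

\item $\cost{X}{k}$ is the expected cost of strategy $X$ with $k$ servers on
$r$. The sequence does not depend on the random choices of $X$. The optimal
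off-line strategy is \OPT. In particular $\cost{\OPT}{1}=\sum_t
d(r_{t-1},r_t)$.

\item $X$ is {\em $B$-efficient} if, for all $r$ and all $h\le k$,
\[ \cost{X}{k}\le B\,\frac{k}{k-h+1}\,\cost{\OPT}{h}. \]

\item $X$ is {\em $(\epsilon,\delta)$-loosely $c$-competitive} if, for all $r$
and $n$, at most $\delta n$ of the values $k\in\{1,\ldots,n\}$ satisfy
\[ \cost{X}{k}>\max\{c\cdot\cost{\OPT}{k},\ \epsilon\cdot\cost{\OPT}{1}\}. \]
This is the definition of \cite{Y02}, with negligible cost measured against
one server as in \cite{Y94}.
\end{itemize}

The classification is in terms of a metric analogue of the Horton--Strahler
number of a tree.
\begin{itemize}
\item An {\em $s$-cluster of depth $0$} is a single point. An {\em $s$-cluster
of depth $n$} is the union of two disjoint $s$-clusters of depth $n-1$, its
{\em halves}, such that the least distance between the halves is at least $s$
times the diameter of each.

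\item The {\em rank} of $M$ is the supremum of the depths of the $2$-clusters
in $M$.
\end{itemize}
Weighted stars, trees of bounded depth and spaces of bounded aspect ratio have
finite rank. The line, the integers, the Cantor set and every connected
unweighted graph of infinite diameter have infinite rank.

\subsection{Finite rank: the caching bounds hold}

In \S2 we prove the following.

\begin{theorem}\label{upper}
Every metric space of finite rank $R$ has a deterministic
$2^{O(R)}$-efficient on-line strategy.
\end{theorem}

The dependence on $h$ and $k$ is optimal, since no deterministic strategy beats
$\frac{k}{k-h+1}$ on a space with more than $k$ points \cite{MMS}. Constant
loose competitiveness follows by an argument of Young (Lemma~\ref{loose}).

The proof embeds the space in a tree of bounded depth, and shows that on trees
of depth $D$ a strategy we call \PC\ is $O(D\log D)$-efficient. Apart from a
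small simplification, this strategy is due to Bansal, Eli\'a\v{s}, Je\.z and
Koumoutsos \cite{BEJK}. It is a variant of double coverage \cite{CL} with
unequal speeds. For $k=(1+\gamma)h$ with $0<\gamma\le1$, they proved a ratio of
$O(D(2D/\gamma)^{D+1})$, and for $k\ge 2^Dh$ a ratio of $O(D2^D)$. What is new
here is the potential function, which gives $O(D\log D/\gamma)$ and remains
valid down to $k=h$. Bounds linear in $D$ were known for randomized strategies
on hierarchically separated trees and for fractional strategies on trees
\cite{BCLLM,BGMN}.

\subsection{Infinite rank: no better than one server}

In \S3 we show that both guarantees fail on every other space.

\begin{theorem}\label{lower}
There is a constant $c_0$ such that for each $\epsilon\in(0,1/2]$ some
$h=\exp(O(\epsilon^{-2}\ln^3(1/\epsilon)))$ has the following property. Let
$K\ge h$, and let $M$ have rank at least $c_0\ln(1/\epsilon)\ln K$. Then for
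every randomized on-line strategy $X$ and every $b$ there is a sequence $r$
with
\[ \cost{\OPT}{h}\le\epsilon\cdot\cost{\OPT}{1} \]
and
\[ \cost{X}{k}\ge(1-\epsilon)\,\cost{\OPT}{1}+b\qquad\mbox{for all }k\le K. \]
\end{theorem}

A strategy that uses just one of its servers pays exactly $\cost{\OPT}{1}$. On
a space of infinite rank, no on-line strategy can guarantee to save even one
percent of this, even on sequences where the optimum saves almost all of it.
Corollary~\ref{dichotomy} combines the two theorems into a list of equivalent
conditions.

Theorem~\ref{lower} has three quantitative consequences.
\begin{itemize}
\item On every space of infinite rank, and for every $k$, the randomized ratio
against $h$ servers is $\Omega(\sqrt{\ln h}/(\ln\ln h)^{3/2})$.

\item On such a space no randomized strategy is loosely
$(\ln k)^{\gamma}$-competitive in the original sense of \cite{Y94}, for any
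$0<\gamma<1/2$. (Take $\epsilon=\frac12(\ln K)^{-\gamma}$, so that $h=o(K)$.)
For paging, a loose ratio of about $2\ln\ln k$ is attainable \cite{Y94}.

\item On a space of finite rank $R$, every $B$-efficient strategy has
$B=\Omega(\sqrt R/\ln^2R)$. (Take $K=2h$.) So a family of spaces admits a
common constant $B$ exactly when its ranks are bounded.
\end{itemize}

The closest earlier result is by Bienkowski, Byrka, Coester and Je\.z
\cite{BBCJ}. They constructed a tree on which the randomized ratio is
$\Omega(\log\log h)$ for every $k$. Before that only constant lower bounds were
known for large $k$ \cite{BEJK,CKL}. Their construction nests a paging lower
bound and needs large branching, whereas ours needs only binary splits at
arbitrary scales. We accumulate the $\sqrt N$ fluctuation of $N$ fair coins
over many scales. That idea is also central to the $\Omega(\log^2k)$ lower
bound of Bubeck, Coester and Rabani \cite{BCR} for $h=k$.

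\section{Spaces of Finite Rank}

We first describe and analyze \PC\ on trees. We then show that every space of
finite rank is close to a shallow tree.

\subsection{The algorithm}

Fix a tree, possibly infinite, with positive edge lengths. Requests are to
nodes. Root the tree at $r_0$, and suppose that every node is within $D$ edges
of the root. We regard edges as segments on which servers may stop.
\begin{itemize}
\item The $i$th edge on a path from the root has {\em level} $D+1-i$. Levels
lie in $\{1,\ldots,D\}$ and decrease downward.
\item For a point $p$ of the tree, $T_p$ is the part of the tree at or below
$p$, and $x_p$ is the number of on-line servers in $T_p$.
\end{itemize}

The strategy is given in Figure~\ref{alg}. It does not depend on $h$.

\begin{figure}[htb]
\hrule\medskip
\noindent\PC. Let $v$ be the requested node and $P$ the path from the root to
$v$. Until a server is on $v$, move servers continuously as follows.
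\begin{enumerate}
\item If $P$ contains a server, move one that is closest to $v$ down toward $v$
at speed $1$. Let $U$ be the component containing $v$ when that server's
position is removed from the tree. If $P$ contains no server, let $U$ be the
whole tree.
\item Let $x$ be the number of servers in $U$. Call an occupied point $s\in U$
{\em exposed} if no server of $U$ is strictly above it. From each exposed point
$s$, move one server up at speed $x_s/x$.
\end{enumerate}
\hrule
\caption{The tree strategy. The two steps run simultaneously.}\label{alg}
\end{figure}

No server of $U$ is on $P$, so every moving server approaches $v$. The set of
moving servers and their speeds change only when a server reaches a node. This
happens finitely often, and every positive speed is at least $1/k$, so the
request is served. The sets $T_s$, for $s$ exposed, partition the servers of
$U$. Hence the rising servers have total speed $1$ whenever $x>0$.

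\subsection{Analysis of the algorithm}

Fix $h\le k$ and an optimal off-line solution with $h$ servers. We let \OPT\
serve each request first, and we assume that its servers rest on nodes.
\begin{itemize}
\item $y_p$ is the number of off-line servers in $T_p$.
\item $z(x,y)=\max\{0,1-y/x\}$ is the fraction of $x\ge1$ on-line servers that
are in excess of $y$ off-line servers.
\item $\rho=\frac{k}{k-h+1}$, $\lambda=\frac{D}{D+1}$, and
$A_\ell=4D\rho\,\lambda^{\ell-D-1}$. Thus $A_{\ell+1}=\lambda A_\ell$ and
\[ 4D\rho=A_{D+1}\le\cdots\le A_1\le 4eD\rho\le 11D\rho. \]
\item $H_D=1+\frac12+\cdots+\frac1D$.
\end{itemize}
Define
\[ g_\ell(x,y)=A_\ell\min\{z(x,y),\lambda\}-(2\ell-1),\qquad
   f_\ell(x,y)=4Dy+\sum_{i=1}^x g_\ell(i,y). \]
The potential is
\[ \Phi=\int f_{\ell(p)}(x_p,y_p)\,dp, \]
where the integral is with respect to length and $\ell(p)$ is the level of the
edge containing $p$. Only finitely many edges contribute. Initially $\Phi=0$.

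The linear dependence of $g_\ell$ on $z$ lets us average over subtrees. The cap
at $\lambda$ costs a factor $\lambda$ per level in this averaging, and in
return it keeps the effect of off-line moves free of a factor $\log k$.

\begin{lemma}\label{optmove}
$\Phi$ is never negative. A move of \OPT\ increases $\Phi$ by at most
$11DH_D\rho$ times the distance moved.
\end{lemma}
\begin{proof}
If $i\ge2y$ then $\min\{z(i,y),\lambda\}\ge1/2$, so $g_\ell(i,y)>0$. There are
at most $2y$ other terms in the sum defining $f_\ell$, and each is at least
$-2D$. Hence $f_\ell\ge0$.

An off-line server that crosses $p$ changes $y_p$ by one. Since $g_\ell$ is
nonincreasing in $y$, raising $y$ by one increases $f_\ell$ by at most $4D$.

Now lower $y+1$ to $y$. The term $\min\{z(i,\cdot),\lambda\}$ increases by at
most $1/i$. It stays $0$ if $i\le y$, and it stays $\lambda$ if
$i\ge(D+1)(y+1)$. For $j=1,\ldots,D$, the values of $i$ with
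$j(y+1)\le i<(j+1)(y+1)$ contribute at most $1/j$ in total. So $f_\ell$
increases by at most $A_\ell H_D$.
\end{proof}

\begin{lemma}\label{algmove}
While \PC\ moves, $\Phi$ decreases at least as fast as cost is incurred.
\end{lemma}
\begin{proof}
Let $y$ be the number of off-line servers in $U$. If a server is descending,
let $\ell$ be the level of its edge. Otherwise put $\ell=D+1$. In both cases
each rising server is on an edge of level less than $\ell$.

A server rising from $s$ on an edge of level $\ell'$ lowers $\Phi$ by
$g_{\ell'}(x_s,y_s)$ per unit distance. Since $\min\{z,\lambda\}\ge\lambda z$
for $z\in[0,1]$, and $\ell'\le\ell-1$,
\[ g_{\ell'}(x_s,y_s)\ge A_\ell\,z(x_s,y_s)-(2\ell-3). \]
The off-line server on $v$ is in $U$ but in no $T_s$, because no exposed point
is on $P$. So $\sum_s y_s\le y-1$, while $\sum_s x_s=x$. If $x>0$, the rising
servers therefore lower $\Phi$ at a rate of at least
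\begin{equation}\label{rise}
A_\ell\sum_s\frac{\max\{0,x_s-y_s\}}{x}-(2\ell-3)
\ \ge\ A_\ell\,\frac{\max\{0,x+1-y\}}{x}-(2\ell-3).
\end{equation}

Suppose that no server is descending. Then $x=k$, $y=h$, and cost accrues at
rate $1$. The right side of (\ref{rise}) is $4D-(2D-1)\ge1$.

Suppose that a server is descending. It changes $\Phi$ at rate
\[ g_\ell(x+1,y)\le A_\ell\,\frac{\max\{0,x+1-y\}}{x+1}-(2\ell-1). \]
If $x=0$, this is at most $-1$ because $y\ge1$, and cost accrues at rate $1$.
If $x>0$, subtracting (\ref{rise}) shows that $\Phi$ changes at a rate of at
most $-2$, and cost accrues at rate $2$.
\end{proof}

\begin{corollary}\label{tree}
If every node is within $D$ edges of the first request, then \PC\ is
$11DH_D$-efficient.
\end{corollary}

\subsection{From finite rank to shallow trees}

The first lemma is the usual device of skipping levels to increase separation
(see, e.g., \cite{BLMN}).

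\begin{lemma}\label{skip}
For integers $\mu\ge1$ and $n\ge0$, a $2$-cluster of depth $\mu n$ contains a
$2^\mu$-cluster of depth $n$.
\end{lemma}
\begin{proof}
We use induction on $n$; the case $n=0$ is trivial. Let the halves be at
distance $\Delta$, so that each has diameter at most $\Delta/2$. Passing from a
$2$-cluster to one of its halves at least halves the diameter. Do this $\mu-1$
more times on each side. This gives two $2$-clusters of depth $\mu(n-1)$, of
diameter at most $2^{-\mu}\Delta$, at distance at least $\Delta$. Apply the
induction hypothesis inside each.
\end{proof}

Next we pass to an ultrametric by means of chains, as is standard for uniformly
disconnected spaces \cite{DS}. An ultrametric is a metric $u$ satisfying
$u(x,y)\le\max\{u(x,w),u(w,y)\}$. All balls below are closed.

\begin{lemma}\label{ultra}
If $(M,d)$ has finite rank $R$, there is an ultrametric $u$ on $M$, of rank
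less than $(R+1)(3R+4)$, with $u\le d\le8^{R+1}u$.
\end{lemma}
\begin{proof}
For $\tau>0$, a {\em $\tau$-chain} is a finite sequence of points whose
consecutive distances are at most $\tau$. We claim that if a $\tau$-chain
starts at $x$ and ends at distance at least $8^n\tau$ from $x$, then the ball
of radius $8^n\tau$ about $x$ contains a $2$-cluster of depth $n$.

For $n=0$ this is trivial. For $n>0$ put $w=8^{n-1}\tau$, and let $y$ be the
first point of the chain with $d(x,y)\ge6w$. Then $d(x,y)\le7w$, so the chain
ends at distance at least $w$ from $y$. By induction, the balls of radius $w$
about $x$ and about $y$ contain $2$-clusters of depth $n-1$. These have
diameter at most $2w$ and are at least $4w$ apart. Their union proves the
claim.

Let $u(x,y)$ be the infimum of the $\tau$ for which a $\tau$-chain joins $x$ to
$y$. Clearly $u\le d$, and concatenating chains gives the ultrametric
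inequality. The claim with $n=R+1$ gives $d\le8^{R+1}u$.

Put $\mu=3R+4$, so that $2^\mu=2\cdot8^{R+1}$. A $2^\mu$-cluster for $u$ is
then a $2$-cluster for $d$. By Lemma~\ref{skip}, $u$ has rank less than
$\mu(R+1)$.
\end{proof}

\begin{lemma}\label{shallow}
An ultrametric space $(M,u)$ of finite rank $Q\ge1$ maps to the nodes of a tree
of depth at most $Q$ whose distance $d_T$ satisfies $u/2\le d_T\le2Qu$.
\end{lemma}
\begin{proof}
Let $t_\ell(x)$ be the infimum of the radii of the balls about $x$ that contain
a $2$-cluster of depth $\ell$. Then
$t_1(x)\le\cdots\le t_Q(x)<t_{Q+1}(x)=\infty$.

If $u(x,y)<t_\ell(x)$ then $t_\ell(y)=t_\ell(x)$, because balls about $x$ and
$y$ of equal radius at least $u(x,y)$ coincide. Hence
\[ x\sim_\ell y\quad\Longleftrightarrow\quad
   x=y\ \mbox{ or }\ u(x,y)<t_{\ell+1}(x) \]
defines an equivalence relation for $0\le\ell\le Q$, and $t_{\ell+1}$ is
constant on each of its classes. The relations get coarser as $\ell$ grows. The
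classes of $\sim_0$ are single points, since any two points form a cluster of
depth $1$. The relation $\sim_Q$ has one class.

Make a node for each class of each relation. Join the $\sim_{\ell-1}$-class of
$x$ to the $\sim_\ell$-class of $x$ by an edge of length $t_\ell(x)$. For
$x\ne y$, let $\ell\ge1$ be least with $x\sim_\ell y$. Then
\[ d_T(x,y)=\sum_{i=1}^\ell\bigl(t_i(x)+t_i(y)\bigr). \]
Since $x\not\sim_{\ell-1}y$, both $t_\ell(x)$ and $t_\ell(y)$ are at most
$u(x,y)$. This gives the upper bound.

Suppose that both were less than $u(x,y)/2$. Then the balls of radius
$u(x,y)/2$ about $x$ and $y$ would each contain a $2$-cluster of depth $\ell$.
These balls have diameter at most $u(x,y)/2$, and every distance between them
equals $u(x,y)$. The union of the two clusters would show that
$t_{\ell+1}(x)\le u(x,y)$, contrary to $x\sim_\ell y$. This gives the lower
bound. Finally, contract any edges of length zero.
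\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Suppose that $M$ maps to the nodes of a tree of depth $Q$, with
$\alpha d\le d_T\le\alpha'd$. Every node is within $2Q$ edges of the first
request. Simulate \PC\ on the tree, and move a real server only when its
simulated copy serves a request. The real cost is at most $1/\alpha$ times the
simulated cost. The optimum in the tree is at most $\alpha'$ times the optimum
in $M$. By Corollary~\ref{tree}, the resulting strategy is
$22QH_{2Q}\alpha'/\alpha$-efficient.

If $M$ has more than one point, Lemmas~\ref{ultra} and~\ref{shallow} provide
such a tree with $Q=O(R^2)$ and $\alpha'/\alpha\le4Q\cdot8^{R+1}$.
\end{proof}

When $M$ is itself ultrametric, Lemma~\ref{ultra} is not needed, and the
constant is $O(R^2\log R)$.

\section{Spaces of Large Rank}

Here we prove Theorem~\ref{lower}. The requests follow a random walk on a deep
cluster. Its rates are balanced so that the expected distance from a spare
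server to the request hardly decreases, wherever that server is placed. This
gives the on-line bound (Lemma~\ref{online}). An off-line solution knows in
advance which half of each subcluster will be slightly favored. Over many
levels, these small advantages let it cover most requests with a thin layer of
servers (Lemmas~\ref{bad} and~\ref{offline}).

\subsection{The request sequence}

Given $\epsilon$ and $K$, we set the following parameters.
\begin{itemize}
\item $\delta=\epsilon/400$ and $L=\ln(1/\delta)$.
\item $N$ is the least odd integer with $\sqrt N\ge L/\delta$, and
$a=1/(3\sqrt N)$.
\item $j=\lceil\log_{3/2}(1/\delta)\rceil$, $m=j+\lceil18NL\rceil$, and
$h=2^m$.
\item $\mu=\lceil\log_2m\rceil$, $\eta=2^{-\mu}$, and $\theta=1/(2-\eta)$.
\item $n=\lceil\log_{3/2}(K/\delta)\rceil$.
\end{itemize}
Then $h$ has the size claimed in the theorem. Since $K\ge h$, we have
$m\le n=O(\ln K)$. Also $\eta\le1/m\le\delta$ and $\theta\le2/3$, so
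\begin{equation}\label{params}
\theta^j\le\delta,\qquad K\theta^n\le\delta,\qquad
(2\theta)^m=(1-\eta/2)^{-m}\le2.
\end{equation}
Because $1-\eta=(1-\theta)/\theta$, for $0\le\ell\le n$ we have
\begin{equation}\label{geom}
(1-\eta)\sum_{i=\ell+1}^n\theta^i=\theta^\ell-\theta^n,
\qquad\mbox{and hence}\qquad\sum_{i=\ell+1}^n\theta^i\le2\theta^\ell.
\end{equation}

For a suitable $c_0$, the rank of $M$ is at least $\mu n$. By Lemma~\ref{skip},
$M$ contains a $(1/\eta)$-cluster of depth $n$. View its points as the leaves
of a complete binary tree.
\begin{itemize}
\item The {\em height} of a node is $0$ at the leaves and $n$ at the root.
\item $\Delta_v$ is the distance between the two halves of an internal node
$v$. If $w$ is an internal node strictly below $v$, then
$\Delta_w\le\eta\Delta_v$.
\item For distinct leaves $x,y$ with lowest common ancestor $v$, put
$u(x,y)=\Delta_v$. Then $u$ is an ultrametric, and $u\le d\le(1+2\eta)u$. In
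particular, any two leaves below $v$ are within distance $2\Delta_v$.
\end{itemize}

Each internal node holds a {\em tape} of $N$ bits and a {\em head} on one of
them. The bit under the head selects a child. Following the selected children
from the root gives the path of {\em active} nodes, and the request $r_t$ is
the active leaf at time $t$. At time $0$, all bits and head positions are
independent and uniform.

In each step at most one node {\em advances}. An active node $v$ of height
$\ell\ge1$ advances with probability
\[ p_v=2\kappa\,\theta^\ell/\Delta_v, \]
and inactive nodes do not advance. Here $\kappa>0$ is a constant small enough
that these probabilities sum to at most $1$ on every path. When a node
advances, its head moves one place to the right. If the head was on the last
bit, the node instead gets a fresh random tape, with the head on the first bit.

\begin{lemma}\label{stationary}
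At each time, all bits and head positions are independent and uniform.
\end{lemma}
\begin{proof}
Let $S_v$ be the stochastic matrix that advances $v$. Let $J_v$ be the diagonal
$0$--$1$ matrix indicating the states in which $v$ is active. The transition
matrix is $I+\sum_vp_vJ_v(S_v-I)$. Now $S_v$ acts only on the tape and head of
$v$, and preserves their uniform distribution. The matrix $J_v$ depends only on
other nodes. So each term of the sum annihilates the uniform distribution on
states.
\end{proof}

\subsection{The on-line cost}

\begin{lemma}\label{online}
Fix a randomized on-line strategy $X$. With probability tending to $1$ as
$T\to\infty$, the sequence $r_0,\ldots,r_T$ satisfies
\[ \kappa T/2\le\cost{\OPT}{1}\le(1+5\delta)\kappa T \]
and $\cost{X}{k}\ge(1-3\delta)\kappa T$ for all $k\le K$.
\end{lemma}
\begin{proof}
Fix $k\le K$. By the triangle inequality we may assume that $X$ moves a server
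only to serve a request, so that its servers are always on leaves.

Condition on the random choices of $X$ and on the history up to time $t$,
meaning all head movements and all bits that have been under a head. The bits
not yet read are fair and independent. So an active node $v$ of height $i$
{\em flips} in the next step, that is, changes its selected child, with
probability $p_v/2=\kappa\theta^i/\Delta_v$.

Let $x$ be a leaf, and let $\ell$ be the height of the lowest common ancestor
of $x$ and $r_t$. Consider the effect of a flip at $v$ on the $u$-distance from
$x$ to the request. If $v$ has height less than $\ell$, there is none. If $v$
has height $\ell$, the distance falls by at most $\Delta_v$. If $v$ has height
more than $\ell$, it rises by at least $(1-\eta)\Delta_v$. By (\ref{geom}), the
conditional expectation of $u(x,r_{t+1})-u(x,r_t)$ is at least
\[ \kappa\bigl(-\theta^\ell+\theta^\ell-\theta^n\bigr)=-\kappa\theta^n
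   \quad\mbox{if }x\ne r_t,\qquad\qquad
   \kappa(1-\theta^n)\quad\mbox{if }x=r_t. \]

Let $Z_t$ be the sum of $u(x,r_{t+1})-u(x,r_t)$ over the positions $x$ of the
$k$ servers after $r_t$ is served. At least one server is on $r_t$, so $Z_t$
has conditional expectation at least
$\kappa(1-k\theta^n)\ge\kappa(1-\delta)$.

Let $\Psi_t$ be the sum of $u(x,r_t)$ over the same positions. Since $u$ is a
metric and $u\le d$, serving $r_{t+1}$ costs at least
$\Psi_t+Z_t-\Psi_{t+1}$. The total cost is therefore at least
$\sum_{t<T}Z_t-\Psi_T$.

Both $Z_t$ and $\Psi_T$ are bounded independently of $T$. By the law of large
numbers for bounded martingale differences, the cost is at least
$(1-2\delta)\kappa T$ with probability $1-o(1)$, over $r$ and the choices of
$X$ together. By Markov's inequality, with probability $1-o(1)$ the sequence
$r$ is one for which this fails with conditional probability at most $\delta$.
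For such $r$ we have $\cost{X}{k}\ge(1-3\delta)\kappa T$. Take a union bound
over $k\le K$.

Finally, the conditional expectation of $d(r_t,r_{t+1})$ lies between
$\kappa\sum_{i=1}^n\theta^i$ and $1+2\eta$ times this. By (\ref{geom}) it lies
between $(1-\delta)\kappa$ and $\frac{1+2\eta}{1-\eta}\kappa\le(1+4\delta)\kappa$.
The same law of large numbers gives the bounds on $\cost{\OPT}{1}$.
\end{proof}

\subsection{The off-line cost}

We give a fractional solution. It moves a total mass of at most $h$ among the
leaves, pays mass times distance, and has mass at least $1$ on each request.
Its cost is an upper bound on $\cost{\OPT}{h}$. Indeed, after padding with idle
mass it is a flow of value $h$ in the time-expanded network, with a lower bound
of $1$ at each request, and this minimum-cost flow problem has an integral
optimum (compare \cite{CKPV,Y94}).

At each time, assign {\em densities} to the active node of height $m$ and its
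descendants, as follows.
\begin{itemize}
\item The active node of height $m$ has density $\delta$.
\item The {\em favorite} child of a node is the one selected by a majority of
the $N$ bits on its tape, including those not yet read.
\item A node of density $q$ and height in $\{j+1,\ldots,m\}$ gives density
$q+aq(1-q)$ to its favorite child and $q-aq(1-q)$ to the other.
\item A node of height at most $j$ passes its density unchanged to both
children.
\end{itemize}
Both maps $q\mapsto q\pm aq(1-q)$ are increasing and take $(0,1)$ into itself.
The solution has two parts.
\begin{itemize}
\item The {\em bulk} puts mass $2q$ on each leaf of density $q$. So a node of
height $\ell$ and density $q$ has mass $2^{\ell+1}q$ below it. A time is
{\em bad} if the active node of height $j$ has density less than $1/2$. At all
other times the bulk serves the request.
\item The {\em follower} is one more server. It starts on $r_0$. It moves to
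$r_t$ if time $t$ is bad, or if a node of height more than $j$ has just
advanced.
\end{itemize}
The total mass is $2\delta\cdot2^m+1\le h$.

\begin{lemma}\label{bad}
Each time is bad with probability at most $\delta$.
\end{lemma}
\begin{proof}
Reveal the active path from the top down. By Lemma~\ref{stationary}, each node
reached has a uniform tape and head, independent of everything above it. It
selects its favorite with probability $(1+\beta)/2$, where $\beta$ is the
probability that the other $N-1$ bits are tied:
\[ \beta=\binom{N-1}{(N-1)/2}2^{-(N-1)}\ge\frac1{\sqrt{2N}}\ge2a. \]

Follow the quantity $(1-q)/q$ from height $m$ down to height $j$. A step to the
favorite child multiplies it by
\[ \frac{1-aq}{1+a(1-q)}=1-\frac{a}{1+a(1-q)}\le1-\frac a{1+a}. \]
A step to the other child multiplies it by
\[ \frac{1+aq}{1-a(1-q)}=1+\frac{a}{1-a(1-q)}\le1+\frac a{1-a}. \]
So the conditional expectation of the factor is at most
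\[ 1+\frac a2\left(\frac{1-\beta}{1-a}-\frac{1+\beta}{1+a}\right)
   =1-\frac{a(\beta-a)}{1-a^2}\le1-a^2. \]
The quantity starts below $1/\delta$, and $a^2(m-j)\ge2L$. Its expectation at
height $j$ is therefore at most $e^{-2L}/\delta=\delta$. At a bad time it
exceeds $1$, so Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{offline}
$\E[\cost{\OPT}{h}]\le74\,\delta\kappa T+O(1)$, where the last term does not
depend on $T$.
\end{lemma}
\begin{proof}
The $O(1)$ term pays for spreading out the bulk at time $0$. We bound three
contributions to the expected cost of a later step, using (\ref{params}) and
(\ref{geom}). Note that $2\Delta_vp_v=4\kappa\theta^\ell$ for a node $v$ of
height $\ell$.

\smallskip\noindent{\em The follower.}
The follower is always below the active node of height $j$. So if a node $v$ of
greater height advances, the follower pays at most $2\Delta_v$. In any other
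step, the new time is bad exactly when the previous time was. In that case the
follower is on the previous request, and it pays at most $2\Delta_v$ if $v$
advances and nothing if no node does. By Lemma~\ref{bad}, its expected cost is
at most
\[ \sum_{\ell>j}4\kappa\theta^\ell+\delta\sum_{\ell=1}^{j}4\kappa\theta^\ell
   \le8\kappa\theta^j+8\delta\kappa\le16\,\delta\kappa. \]

\smallskip\noindent{\em The bulk, when a node above height $m$ advances.}
If that node is $v$, then at worst the whole bulk moves a distance $2\Delta_v$.
The expected cost is at most
\[ 2\delta\cdot2^m\sum_{\ell>m}4\kappa\theta^\ell
   \le16\,\delta\kappa\,(2\theta)^m\le32\,\delta\kappa. \]

\smallskip\noindent{\em The bulk, when any other node advances.}
Let that node be $v$, of height $\ell$. The densities change only if
$j<\ell\le m$ and the favorite of $v$ changes. This requires the head of $v$ to
be on the last bit. By Lemma~\ref{stationary}, that has probability $1/N$ given
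that $v$ is active.

When the favorite changes, the density of one child rises by
$2aq(1-q)\le a/2$, and the density of the other falls by as much. The density
maps are increasing, so every leaf below the first child gains mass and every
leaf below the second loses mass. It is therefore enough to move the net
amount, at most $2^\ell a/2$, a distance at most $2\Delta_v$. Since
$m-j\le19NL$, the expected cost is at most
\[ \sum_{\ell=j+1}^m\frac{2^\ell a}{2N}\cdot4\kappa\theta^\ell
   \le\frac{4\kappa a(m-j)}N\le\frac{76\,\kappa L}{3\sqrt N}
   \le26\,\delta\kappa. \]

\smallskip
The three contributions add up to $74\,\delta\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
For large $T$, Lemma~\ref{offline} and Markov's inequality give
$\cost{\OPT}{h}\le200\,\delta\kappa T$ with probability at least $1/2$. So some
$r$ satisfies both this and the conclusions of Lemma~\ref{online}. For this
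$r$,
\[ \cost{\OPT}{h}\le400\,\delta\cdot\cost{\OPT}{1}=\epsilon\cdot\cost{\OPT}{1}. \]
For every $k\le K$,
\[ \cost{X}{k}-(1-\epsilon)\,\cost{\OPT}{1}
   \ge\bigl(1-3\delta-(1-400\delta)(1+5\delta)\bigr)\kappa T
   \ge\delta\kappa T, \]
which exceeds $b$ once $T$ is large.
\end{proof}

\section{Loose Competitiveness}

Efficiency implies loose competitiveness on any metric space. The argument is
Young's \cite{Y02}; we repeat it to keep track of $B$.

\begin{lemma}\label{loose}
For $0<\epsilon,\delta<1$, a $B$-efficient strategy with $B\ge1$ is
$(\epsilon,\delta)$-loosely $c$-competitive for
$c=\frac{2B}{\delta}\log_2\frac{2B}{\epsilon}$.
\end{lemma}
\begin{proof}
Fix $r$ and $n$. Put $\Lambda=\log_2(2B/\epsilon)$ and
$w=\lfloor\delta n/\Lambda\rfloor$, so that $c\ge2Bn/(w+1)$. Call $k\le n$
{\em exceptional} if $\cost{X}{k}$ exceeds both $c\cdot\cost{\OPT}{k}$ and
$\epsilon\cdot\cost{\OPT}{1}$. If $w=0$, efficiency with $h=k$ shows that no
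value is exceptional. So let $w\ge1$.

If $k$ is exceptional and $k+w\le k'\le n$, then
\[ \cost{X}{k'}\le\frac{Bn}{w+1}\,\cost{\OPT}{k}\le\frac12\,\cost{X}{k}. \]
List every $w$th exceptional value, starting with the smallest. The cost at
least halves from each listed value to the next. It starts at no more than
$B\cdot\cost{\OPT}{1}$, by efficiency with $h=1$, and it stays above
$\epsilon\cdot\cost{\OPT}{1}$. So the list has at most $\Lambda$ entries, and
at most $w\Lambda\le\delta n$ values are exceptional.
\end{proof}

\begin{corollary}\label{dichotomy}
For a metric space $M$, the following are equivalent.
\begin{enumerate}
\item[(a)] $M$ has finite rank.
\item[(b)] $M$ embeds with finite distortion in the nodes of a weighted tree of
finite depth.
\item[(c)] Some deterministic on-line strategy is
$O(\frac k{k-h+1})$-competitive for all $h\le k$.
\item[(d)] Some deterministic on-line strategy is $(\epsilon,\delta)$-loosely
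$O(\frac1\delta\log\frac2\epsilon)$-competitive for all
$\epsilon,\delta\in(0,1)$.
\item[(e)] There is a constant $c$ such that, for every $h$, some randomized
on-line strategy with some finite number of servers is $c$-competitive against
$h$ servers, with an additive constant allowed.
\item[(f)] Some randomized on-line strategy is $(\epsilon,\delta)$-loosely
$c$-competitive for some $c$ and some $\epsilon,\delta\in(0,1)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Lemmas~\ref{ultra} and~\ref{shallow} show that (a) implies (b). Given (b), the
proof of Theorem~\ref{upper} yields an $O(1)$-efficient deterministic strategy.
This gives (c), and by Lemma~\ref{loose} it gives (d). Clearly (c) implies (e),
and (d) implies (f).

It remains to show that (e) and (f) fail when the rank is infinite. In that
case Theorem~\ref{lower} applies for every $K\ge h$. Given $c$ and
$\epsilon<1$, apply it with a parameter $\epsilon'$ so small that
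$1-\epsilon'>\max\{\epsilon,c\epsilon'\}$. We obtain an $h$ such that, for
every $X$, $K\ge h$ and $b$, some sequence satisfies
\[ \cost{X}{k}>\max\{c\cdot\cost{\OPT}{h},\ \epsilon\cdot\cost{\OPT}{1}\}+b
   \qquad\mbox{for all }k\le K. \]
This refutes (e). Since $\cost{\OPT}{k}\le\cost{\OPT}{h}$ for $k\ge h$, it also
makes every $k\in\{h,\ldots,K\}$ exceptional. For large $K$ these are more than
$\delta K$ values, which refutes (f).
\end{proof}

\section{Concluding Remarks}

The classification is complete, but the constants in it are not tight. For a
space of rank $R$, the least $B$ for which a $B$-efficient strategy exists lies
between $R^{1/2-o(1)}$ and $2^{O(R)}$. For ultrametrics the upper bound is
$O(R^2\log R)$, so there the rank determines $B$ up to a polynomial. The
exponential loss occurs only in Lemma~\ref{ultra}. Does the polynomial relation
hold on every metric space?

On spaces of infinite rank we have shown that the ratio grows with $h$, but we
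have not determined its rate of growth. The sequences of \S3 use only an
approximately ultrametric subset, and richer geometry may force faster growth.

Finally, the loose ratio in Lemma~\ref{loose} depends on $k$ in no way, while
by Theorem~\ref{lower} no such bound exists on the line, even for
$\epsilon=0.99$. A model that explains constant ratios on the line will
therefore need a different notion of negligible cost, or a restriction on the
request sequences that excludes the random walks of \S3.

\end{document}
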